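\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[body={147mm,225mm}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{trm}{Theorem}[section]
\newtheorem{lem}[trm]{Lemma}
\newtheorem{prop}[trm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[trm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\BB}{\mathscr B}
\newcommand{\hh}{\mathfrak h}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nn}{|\hspace{-0.4mm}|\hspace{-0.4mm}|}
\newcommand{\tr}{\operatorname{tr}}
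\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Exponential relaxation of a quantum Langevin equation]{Exponential Relaxation of a Non-Markovian Quantum Langevin Equation with a Large Anharmonic Perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a quantum particle coupled to finitely many bosonic heat baths (the Caldeira-Leggett model). It is confined by a harmonic potential plus a smooth perturbation with bounded derivatives. No Markov approximation is made, and the perturbation, the friction and the positive bath temperatures are arbitrary. We prove that the reduced density matrix converges in trace norm, exponentially fast, to a state that does not depend on the initial data. In one dimension the rate is at least $\exp(-CM^\nu)$, where $M$ is the size of the perturbation. For equal temperatures and a bounded perturbation the limit is the reduced equilibrium state of the coupled system. The proof splits off a classical part of the thermal noise. For each of its paths the dynamics is uniformly bounded in an exponentially weighted norm, and every sufficiently fast excursion of the path produces a contraction.
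\end{abstract}

\subjclass[2020]{81S22, 82C10, 82C31, 35Q84}
\keywords{Quantum Langevin equation, Caldeira-Leggett model, non-Markovian dynamics, stationary state, long-time behaviour, exponential decay}

\maketitle

\section{Introduction}\label{sec1}

The subject of this paper is the long-time behaviour of the quantum Langevin equation
\begin{subequations}\label{qle}
\begin{gather}
\dot q=p,\qquad \dot p+\frac{\mathrm d}{\mathrm dt}\int_0^t\kappa(t-s)q(s)\d s+V'(q)=\xi(t),\\
V(x)=\tfrac12\omega_0^2x^2+U(x),
\end{gather}
\end{subequations}
with $t\ge0$ and $\omega_0>0$. The operators $q(t)$ and $p(t)$ are the position and momentum of a particle, whose mass and $\hbar$ are set to one. The function $\kappa$ is a friction kernel, and $\xi$ is an operator-valued Gaussian noise. Equation \eqref{qle} results, without any approximation, from eliminating the bath oscillators in the Heisenberg equations of the Caldeira-Leggett Hamiltonian \cite{FKM,CL,FLO}. Initially the particle is in a state $\rho_0$ and is independent of the baths, each of which is in equilibrium at its own temperature. We are interested in the reduced density matrix $\rho(t)$. Our conditions on the baths and on $U$ are listed in Sections \ref{sec2} and \ref{sec3}.

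If the memory in \eqref{qle} is neglected, one is led to the Wigner-Fokker-Planck equation for the Wigner transform of $\rho(t)$. For that equation, exponential convergence to a unique stationary state was proved in \cite{AGGMMS} for small $U$. Convergence without a rate was obtained in \cite{AFN} for large subquadratic $U$. St\"urzer and Arnold \cite{SA} asked whether exponential convergence persists for potentials that are not nearly quadratic. They established it for a simplified model, in which the potential term is replaced by a convolution.

The same question is older for \eqref{qle} itself. Benguria and Kac \cite{BK} conjectured that a heat bath drives an anharmonic oscillator to equilibrium. Maassen \cite{Ma} proved this for a class of small perturbations $U$, by showing that the Dyson series converges uniformly in time. The later results in \cite{Sp,FL,Ko} also need a small anharmonicity. For systems with finitely many levels there is an extensive theory at weak coupling, see \cite{JP96,BFS,FM} and the recent survey \cite{DJP26}. For classical particles, by contrast, no smallness is required \cite{JP98,RT}.

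\medskip
Here we prove exponential convergence for \eqref{qle} without any small parameter. Let $U'$, $U''$ and $U'''$ be bounded by $M\ge1$. We show that there is a state $\rho_\infty$ such that, for all $\rho_0$,
\begin{equation}\label{main}
\|\rho(t)-\rho_\infty\|_1\le CM^\nu\,\e^{-\lambda t}\big(1+\tr\rho_0(q^2+p^2)\big),\qquad\lambda=\exp(-CM^\nu).
\end{equation}
Here $\|\cdot\|_1$ is the trace norm, $\nu$ is a numerical constant, and $C$ depends only on $\omega_0$ and the baths. The potential may have any number of wells, separated by barriers of any height. An example is the SQUID potential $\frac12\omega_0^2x^2-E\cos x$ of \cite{CL}, for every $E$. The temperatures may differ, in which case $\rho_\infty$ is a non-equilibrium steady state. To our knowledge, no published result gives a rate of convergence for \eqref{qle} outside the perturbative regime.

Two standard tools are unavailable. The maps $\rho_0\mapsto\rho(t)$ do not form a semigroup, so there is no generator on the particle space whose spectrum could be analysed. Also, at different temperatures there is no Gibbs state to work with. We use instead that thermal noise contains an independent classical component, an observation going back to \cite{FV}. It enters the potential as $U(q+X_t)$, with a Gaussian process $X$, and we fix a path of $X$. Whatever the path, the evolution of observables is bounded in a suitable norm, uniformly in time. While $X$ moves very fast, the anharmonic force averages out, and the damped harmonic dynamics contracts this norm by a factor as small as we please. Such episodes are rare, but they occur with positive density, and \eqref{main} follows.

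Several ingredients have well-known precursors. We represent the thermal field as in \cite{JP96}, and we control it with the exponential weights $\cosh$ which are also used in \cite{SA}. The pair of norms in Lemma \ref{lem:two} is modelled on the Doeblin-Fortet inequality and on its use in \cite{HM}. The proof of Lemma \ref{lem:poinc} is a Fock space version of the Maurey-Pisier rotation \cite{Pi}. Averaging a nonlinearity by a fast signal is known in control theory as dither \cite{ZS}.

\medskip
We treat one space dimension first. Section \ref{sec2} describes the harmonic problem, introduces the weighted spaces, and proves a Poincar\'e inequality in them. Section \ref{sec3} contains the analysis of the perturbed dynamics and ends with the main result, Theorem \ref{trm:main}. Section \ref{sec4} extends it to higher dimensions, where a different averaging argument is needed. Two proofs are postponed to Appendix \ref{app}.

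\section{The Harmonic Problem in Weighted Spaces}\label{sec2}

Inner products are antilinear in the first argument. We write $\F$ for the symmetric Fock space over a Hilbert space $\hh$, $\Omega$ for its vacuum, and $\Gamma$, $\mathrm d\Gamma$ for second quantization. With the annihilation operators $a(f)$ we set
\[
\phi(f):=a(f)+a^*(f),\qquad W(f):=\e^{\ii\phi(f)},\qquad\sigma(f,g):=2\Im\la f,g\ra,
\]
so that $[\phi(f),\phi(g)]=\ii\sigma(f,g)$. The letters $C,c$ stand for positive constants that depend only on $\omega_0$ and the baths. They may change from line to line.

\medskip
\noindent{\bf (B) Conditions on the baths:} There are $m\ge1$ baths. The $j$-th one has an inverse temperature $\beta_j\in(0,\infty)$ and a friction spectrum $\gamma_j$ with the following properties:
\begin{enumerate}
\item $\gamma_j$ is even and positive on $\R$, and it is analytic on a strip $|\Im u|\le\theta_0$.
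\item On this strip, $c\,\e^{-|u|^2/c}\le|\gamma_j(u)|\le C(1+|u|)^{-2}$.
\end{enumerate}

The standard example is Ohmic friction with a Drude cutoff, $\gamma_j(u)=\gamma\Lambda^2/(\Lambda^2+u^2)$, for any $\gamma,\Lambda>0$. The friction kernel and the covariance of the centred Gaussian noise are
\begin{equation}\label{noise}
\kappa(t)=\frac1\pi\sum_j\int_\R\gamma_j(u)\e^{\ii ut}\d u,\qquad
\la\xi(r)\xi(t)\ra=\sum_j\int_\R\Sigma_j(u)\e^{\ii u(t-r)}\d u,
\end{equation}
where $\Sigma_j(u):=u\gamma_j(u)/(\pi(1-\e^{-\beta_ju}))$.

Let $G$ solve $\ddot G+\int_0^t\kappa(t-s)\dot G(s)\d s+\omega_0^2G=0$ with $G(0)=0$, $\dot G(0)=1$. For $U=0$ the solution of \eqref{qle} is
\begin{equation}\label{harm}
q_0(t)=\dot G(t)q+G(t)p+\int_0^tG(r)\xi(t-r)\d r,\qquad p_0(t)=\dot q_0(t),
\end{equation}
where $q,p$ are the canonical operators at time zero. As the underlying flow is Hamiltonian, $[q_0(r),q_0(t)]=\ii G(t-r)$ for $r\le t$, see \cite{FLO}. In particular $(q_0(t),p_0(t))$ is a canonical pair.

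We realize \eqref{harm} on the Fock space over
\[
\hh:=\C\oplus L^2(\R,\mathrm ds;\C^m).
\]
The summand $\C$ carries the particle, with $q=\phi(2^{-1/2}\oplus0)$ and $p=\phi(\ii2^{-1/2}\oplus0)$. Thus $\F=L^2(\R)\otimes\F_{\rm b}$, where $\F_{\rm b}$ has the vacuum $\Omega_{\rm b}$. For $\theta>0$ we define multiplication operators and norms on $\hh$ by
\[
w_t:=\e^{-\theta t}\oplus\e^{\theta(s-t)},\qquad\|f\|_{(t)}^2:=\|w_tf\|^2+\|w_t^{-1}f\|^2 .
\]
On the second summand, $\|\cdot\|_{(t)}$ is the $L^2$-norm with weight $2\cosh2\theta(s-t)$. We shall constantly use that $w_t=\e^{-\theta(t-r)}w_r$. The next lemma says that a bath mode located at $s$ interacts with the particle mainly at times near $s$.

\begin{lem}\label{lem:rep}
There exist $\theta>0$, a Gaussian kernel $k(s)=\varepsilon\e^{-s^2/2\ell^2}$, families $(h^t)_{t\ge0}$ and $(\bar h^t)_{t\in\R}$ in $\hh$ which are $C^1$ with respect to $\|\cdot\|_{(0)}$, and real Gaussian processes $X,\bar X$ with $C^1$ paths, such that:
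\begin{enumerate}
\item The process \eqref{harm} can be realized as $q_0(t)=\phi(h^t)+X_t$. Its expectations are obtained by using the state $\rho_0\otimes|\Omega_{\rm b}\ra\la\Omega_{\rm b}|$ and then taking the mean $\E$ over $X$.
\item $\bar h^t(s)=\bar h^0(s-t)$ lies in the second summand of $\hh$, and $\bar X_t=\int_\R k(t-s)\d Z_s$ for a two-sided Brownian motion $Z$. In the vacuum, the stationary process $\bar q(t):=\phi(\bar h^t)+\bar X_t$ has the spectral density $|\int_0^\infty G(r)\e^{-\ii ur}\d r|^2\sum_j\Sigma_j(u)$.
\item $\|\bar h^t\|_{(t)}+\|\dot{\bar h}^t\|_{(t)}\le C$, and for $t\ge0$
\[
\|h^t-\bar h^t\|_{(t)}+\|\dot h^t-\dot{\bar h}^t\|_{(t)}+\big(\E|X_t-\bar X_t|^2+\E|\dot X_t-\dot{\bar X}_t|^2\big)^{1/2}\le C\e^{-\theta t}.
\]
\end{enumerate}
\end{lem}

The proof is given in Appendix \ref{app}. From now on $\theta$ and $k$ are fixed.

\medskip
We next define norms on $\F$. Let $(e_j)$ be an orthonormal basis of $\hh$ which consists of $1\oplus0$ and of bases of the spaces $L^2([n,n+1];\C^m)$, $n\in\Z$. Put
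\[
A_t\Psi:=\sum_je_j\otimes a(w_te_j)\Psi\in\hh\otimes\F,\qquad\V_t:=1+A_t^*A_t=1+\mathrm d\Gamma(w_t^2),
\]
\[
|\Psi|_t:=\|\V_t^{1/2}\Psi\|=\big(\|\Psi\|^2+\|A_t\Psi\|^2\big)^{1/2},\qquad|\Psi|_{2,t}:=|\Psi|_t+|A_t\Psi|_t .
\]
On $\hh\otimes\F$, operators on $\F$ and the norm $|\cdot|_t$ act in the second factor. The norm $|\cdot|_t$ penalizes excitations that have yet to reach the particle, and it discounts those that have already passed. On the $n$-particle space, let $x_i$ be the value of $w_t^2$ at the $i$-th particle. Then $|A_t\Psi|_t^2$ is the expectation of $\sum_ix_i(1+\sum_{l\ne i}x_l)$. Hence
\begin{equation}\label{second}
|A_t\Psi|_t\le\|\V_t\Psi\|.
\end{equation}

\begin{lem}\label{lem:el}
Let $\|f\|_{(t)},\|g\|_{(t)}<\infty$. Let $v$ be the sum of a constant and a function in $C_0^\infty(\R)$, or let $v(x)=\e^{\ii x}$.
\begin{enumerate}
\item $\|\phi(f)\Psi\|\le3\|f\|_{(t)}|\Psi|_t$ and $|\phi(f)\Psi|_t\le C\|f\|_{(t)}|\Psi|_{2,t}$.
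\item $A_tv(\phi(f))\Psi=v(\phi(f))A_t\Psi+w_tf\otimes v'(\phi(f))\Psi$. Consequently,
\begin{align*}
|v(\phi(f))\Psi|_t&\le\big(\|v\|_\infty+\|w_tf\|\,\|v'\|_\infty\big)|\Psi|_t,\\
|v(\phi(f))\Psi|_t&\le C\|v'\|_\infty\|f\|_{(t)}|\Psi|_{2,t}\qquad\text{if }v(0)=0.
\end{align*}
\item Let $s\mapsto f^s$ and $s\mapsto x_s\in\R$ be $C^1$, and put $Y_s:=\phi(f^s)+x_s$. On vectors with $|\Psi|_t<\infty$,
\[
\frac{\mathrm d}{\mathrm ds}v(Y_s)=v'(Y_s)\big(\phi(\dot f^s)+\dot x_s\big)+\frac\ii2\sigma(\dot f^s,f^s)v''(Y_s).
\]
In particular, for $x,y\in\R$, the norm of $\big(v(\phi(f)+x)-v(\phi(g)+y)\big)\Psi$ is at most
\begin{equation}\label{compare}
\Big(\|v'\|_\infty\big(3\|f-g\|_{(t)}+|x-y|\big)+\|v''\|_\infty\|f-g\|\,\|g\|\Big)|\Psi|_t .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
We have $\|a(f)\Psi\|\le\|w_t^{-1}f\|\,\|A_t\Psi\|$ and $\|a^*(f)\Psi\|\le\|a(f)\Psi\|+\|f\|\,\|\Psi\|$. Together with $A_t\phi(f)\Psi=\phi(f)A_t\Psi+w_tf\otimes\Psi$ this gives (i). For exponentials, the identities in (ii) and (iii) follow from the Weyl relations, and Fourier inversion extends them to general $v$. The last bound in (ii) uses $|v(x)|\le\|v'\|_\infty|x|$ and (i). For \eqref{compare}, integrate along the segment from $(g,y)$ to $(f,x)$.
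\end{proof}

Let $\BB$ be the set of bounded operators $B$ on $\F$ such that, for every $f\in\hh$, $B$ preserves the domain of $a(f)$ and the commutators $[a(f),B]$, $[a^*(f),B]$ are bounded. This is a $*$-algebra which contains the operators $v(\phi(f))$ above. For bounded $B$ we set
\[
\|B\|_t:=\sup_{|\Phi|_t,|\Psi|_t\le1}|\la\Phi,B\Psi\ra|,\qquad\osc_t(B):=\inf_{z\in\C}\|B-z\|_t,
\]
and for $B\in\BB$
\[
[B]_t^2:=\sum_j\Big(\big\|[a(w_t^{-1}e_j),B]\big\|_t^2+\big\|[a^*(w_t^{-1}e_j),B]\big\|_t^2\Big),\qquad\nn B\nn_t:=\osc_t(B)+[B]_t .
\]
So $[B]_t$ is a weighted norm of the gradient of $B$. For example,
\begin{equation}\label{weyl}
\nn W(f)\nn_t\le1+\sqrt2\,\|w_t^{-1}f\|.
\end{equation}

\begin{lem}[Poincar\'e inequality]\label{lem:poinc}
Let $B\in\BB$ and $|\Phi|_{2,t},|\Psi|_{2,t}<\infty$. Then
\[
\big|\la\Phi,B\Psi\ra-\la\Omega,B\Omega\ra\la\Phi,\Psi\ra\big|\le[B]_t\big(|\Phi|_t\,|A_t\Psi|_t+|A_t\Phi|_t\,|\Psi|_t\big).
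\]
\end{lem}

\begin{proof}
By truncation we may assume that $\Phi$ and $\Psi$ have finitely many particles and compactly supported wave functions. Define the isometry $J_\alpha f:=\cos\alpha\,f\oplus\sin\alpha\,f$ from $\hh$ to $\hh\oplus\hh$, and put $\Psi_\alpha:=\Gamma(J_\alpha)\Psi\in\F\otimes\F$. Then $\Psi_0=\Psi\otimes\Omega$ and $\Psi_{\pi/2}=\Omega\otimes\Psi$.

Let $a_j:=a(w_t^{-1}e_j)\otimes1$ and $b_j:=1\otimes a(w_te_j)$. On compactly supported functions, $\sum_j|w_te_j\ra\la w_t^{-1}e_j|$ and its adjoint are the identity. Therefore $\partial_\alpha\Psi_\alpha=\sum_j(b_j^*a_j-a_j^*b_j)\Psi_\alpha$. We write $B$ for $B\otimes1$, which commutes with $b_j$ and $b_j^*$. It follows that
\[
\partial_\alpha\la\Phi_\alpha,B\Psi_\alpha\ra=\sum_j\Big(\la\Phi_\alpha,[a_j^*,B]b_j\Psi_\alpha\ra-\la b_j\Phi_\alpha,[a_j,B]\Psi_\alpha\ra\Big).
\]
Now $b_j\Psi_\alpha=\sin\alpha\,(a(w_te_j)\Psi)_\alpha$, and $\|(\V_t^{1/2}\otimes1)\Xi_\alpha\|\le|\Xi|_t$ for every $\Xi$. By the Cauchy-Schwarz inequality in $j$, the derivative is bounded by $\sin\alpha$ times the right hand side of the assertion. It remains to integrate over $[0,\pi/2]$.
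\end{proof}

\section{Analysis of the Perturbed Dynamics}\label{sec3}

We now add the anharmonic part of the potential.

\medskip
\noindent{\bf (C) Condition on $\boldsymbol U$:} $U\in C^3(\R)$ is real, and $M:=1+\max_{1\le l\le3}\|U^{(l)}\|_\infty<\infty$.
\medskip

In this section $K$ denotes constants of the form $CM^\nu$, with numerical exponents $\nu$. They never depend on times, on the path $X$, or on $\|U\|_\infty$. We assume $U\in C_0^\infty(\R)$ until further notice. This restriction is removed by approximation, see Remark \ref{rem:approx}.

In the interaction picture the evolution is given by the unitary propagator
\[
\ii\partial_t\U_{t,r}=U\big(\phi(h^t)+X_t\big)\U_{t,r},\qquad\U_{r,r}=1,
\]
which is a norm convergent Dyson series. Let $\tau_{r,t}(B):=\U_{t,r}^*B\U_{t,r}$, so that $\tau_{r,t}=\tau_{r,s}\circ\tau_{s,t}$. Let $\pi_t$ be the representation of the bounded operators on $L^2(\R)$ defined by the canonical pair $(q_0(t),p_0(t))$. For $\rho_0=|\psi\ra\la\psi|$ the reduced density matrix is given by
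\begin{equation}\label{reduced}
\tr\rho(t)D=\E\big\la\psi\otimes\Omega_{\rm b},\tau_{0,t}(\pi_t(D))\,\psi\otimes\Omega_{\rm b}\big\ra,
\end{equation}
and for mixed states by linearity. The Dyson series shows that $\rho(t)$ depends on the noise only through the covariance \eqref{noise}. So the particular realization in Lemma \ref{lem:rep} is no restriction.

Put $F_s:=U'(\phi(h^s)+X_s)$. Commuting $a(f)$ through the Dyson series, we see that $\U_{t,r}\in\BB$ and
\begin{equation}\label{pull}
\begin{aligned}
\U_{t,r}^*a(f)\U_{t,r}&=a(f)-\ii\int_r^t\la f,h^s\ra\,\tau_{r,s}(F_s)\d s,\\
\U_{t,r}^*a^*(f)\U_{t,r}&=a^*(f)+\ii\int_r^t\la h^s,f\ra\,\tau_{r,s}(F_s)\d s.
\end{aligned}
\end{equation}
In particular, $q(t):=\tau_{0,t}(q_0(t))$ satisfies $q(t)=q_0(t)-\int_0^tG(t-s)U'(q(s))\d s$. This is the integral form of \eqref{qle}.

Up to Proposition \ref{prop:contr}, $X$ is an arbitrary fixed $C^1$ path. Of the family $h$ we only use that
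\[
\|h^t\|_{(t)}+\|\dot h^t\|_{(t)}\le C.
\]
Hence these results apply to $(\bar h,\bar X)$ as well. By Lemma \ref{lem:el} (ii),
\begin{equation}\label{force}
|F_s\Psi|_s\le K|\Psi|_s .
\end{equation}

\begin{lem}\label{lem:lyap}
For $r\le t$,
\begin{equation}\label{lyap}
|\U_{t,r}\Psi|_t\le\e^{-\theta(t-r)}|\Psi|_r+K\|\Psi\|,\qquad|\U_{t,r}\Psi|_{2,t}\le K|\Psi|_{2,r}.
\end{equation}
\end{lem}

\begin{proof}
Write $\Psi_s:=\U_{s,r}\Psi$. Taking $f=w_te_j$ in \eqref{pull} gives
\begin{equation}\label{pullA}
A_t\Psi_t=\e^{-\theta(t-r)}\U_{t,r}A_r\Psi-\ii\int_r^tw_th^s\otimes\U_{t,s}F_s\Psi_s\d s.
\end{equation}
Since $\|w_th^s\|\le C\e^{-\theta(t-s)}$ and $\|F_s\|\le M$, the first estimate follows. For the second one, apply $|\cdot|_t$ to \eqref{pullA}, and use the first estimate and \eqref{force} in both terms.
\end{proof}

\begin{rem}\label{rem:approx}
Let $U$ merely satisfy {\bf (C)}. Mollifying $\chi(x/n)U(x)$, with a cutoff function $\chi$ and $n$ large, we obtain $U_n\in C_0^\infty$ with the following properties. They converge to $U$ locally uniformly, they grow at most linearly uniformly in $n$, and their first three derivatives are bounded by $CM$. So $|U_n-U_{n'}|(x)\le\epsilon_{n,n'}(1+x^2)$, where $\epsilon_{n,n'}\to0$. Lemma \ref{lem:el} (i) gives $\|\phi(h^s)^2\Psi\|\le C|\Psi|_{2,s}$. By Duhamel's formula and \eqref{lyap}, the propagators of the $U_n$ therefore converge strongly. The limit does not depend on the approximation, and it defines the dynamics for $U$. By \eqref{reduced}, the reduced density matrices converge in trace norm for every $t$.
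\end{rem}

The gradient of an observable cannot grow beyond its oscillation. This is a quantum effect: a commutator with the force is bounded without using any derivative of the observable.

\begin{lem}\label{lem:two}
For $r\le t$ and $B\in\BB$,
\[
\osc_r(\tau_{r,t}B)\le K\osc_t(B),\qquad[\tau_{r,t}B]_r\le K\e^{-\theta(t-r)}[B]_t+K\osc_t(B).
\]
In particular, $\nn\tau_{r,t}B\nn_r\le K\nn B\nn_t$.
\end{lem}

\begin{proof}
By \eqref{lyap} we have $\|\tau_{r,t}B\|_r\le K\|B\|_t$. As $\tau_{r,t}$ fixes the constants, the first estimate follows. From \eqref{pull} we obtain
\[
[a(f),\tau_{r,t}B]=\tau_{r,t}\big([a(f),B]\big)+\ii\int_r^t\la f,h^s\ra\,\tau_{r,s}\big([F_s,\tau_{s,t}B]\big)\d s,
\]
and a similar formula for $a^*(f)$. Constants commute with $F_s$, so \eqref{force} yields
\[
\big\|\tau_{r,s}\big([F_s,\tau_{s,t}B]\big)\big\|_r\le K\osc_s(\tau_{s,t}B)\le K\osc_t(B).
\]
Now choose $f=w_r^{-1}e_j=\e^{-\theta(t-r)}w_t^{-1}e_j$ and apply Minkowski's inequality in $j$. The claim follows because
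\[
\Big(\sum_j|\la w_r^{-1}e_j,h^s\ra|^2\Big)^{1/2}=\|w_r^{-1}h^s\|\le C\e^{-\theta(s-r)}.\qedhere
\]
\end{proof}

We turn to the source of contraction. Let $T>0$ and $R:=\e^{\theta T}$. We say that the path $X$ \emph{sweeps at time $t$} if
\begin{equation}\label{sweep}
|\dot X_s-R^2|\le R\qquad\text{for all }s\in[t-T,t].
\end{equation}
The next lemma shows that a sweep brings every state of moderate size close to one and the same coherent state. The constants $K$ do not depend on $T$.

\begin{lem}\label{lem:sweep}
Let $X$ sweep at time $t$, and put $r:=t-T$. There exists $f\in\hh$ with $\|w_tf\|\le K$ such that
\[
|A_tW(-f)\U_{t,r}\Psi|_t\le K/R\qquad\text{whenever }|\Psi|_r\le1\text{ and }|A_r\Psi|_r\le R.
\]
\end{lem}

\begin{proof}
We take $f:=-\int_r^tU'(X_s)h^s\d s$, so that $\|w_tf\|\le K$. By Lemma \ref{lem:el} (ii), $W(-f)$ is bounded by $K$ with respect to $|\cdot|_t$, and $A_tW(-f)=W(-f)(A_t-\ii w_tf\otimes\cdot\,)$. Write $\Psi_s:=\U_{s,r}\Psi$ and $F_s^\circ:=F_s-U'(X_s)$. By \eqref{pullA},
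\[
A_t\Psi_t-\ii w_tf\otimes\Psi_t=R^{-1}\U_{t,r}A_r\Psi-\ii I,\qquad I:=\int_r^tw_th^s\otimes\U_{t,s}F_s^\circ\Psi_s\d s.
\]
According to \eqref{lyap}, the norm $|\cdot|_t$ of the first term is at most $R^{-1}(R^{-1}R+K)\le K/R$.

To estimate $I$ we integrate by parts. The operator $P_s:=U(\phi(h^s)+X_s)-U(X_s)$ commutes with the generator of $\U$ at time $s$. Hence Lemma \ref{lem:el} (iii)  gives
\[
\frac{\mathrm d}{\mathrm ds}\big(\U_{t,s}P_s\Psi_s\big)=\U_{t,s}\big(R^2F_s^\circ+Q_s\big)\Psi_s,
\]
where
\[
Q_s:=(\dot X_s-R^2)F_s^\circ+F_s\phi(\dot h^s)+\frac\ii2\sigma(\dot h^s,h^s)U''(\phi(h^s)+X_s).
\]
Therefore
\[
R^2I=\Big[w_th^s\otimes\U_{t,s}P_s\Psi_s\Big]_{s=r}^{s=t}-\int_r^t\Big(w_t\dot h^s\otimes\U_{t,s}P_s\Psi_s+w_th^s\otimes\U_{t,s}Q_s\Psi_s\Big)\d s.
\]
Lemma \ref{lem:lyap} gives $|\Psi_s|_s\le K$ and $|\Psi_s|_{2,s}\le KR$. With Lemma \ref{lem:el} (i), (ii) and \eqref{sweep} we conclude that $|P_s\Psi_s|_s+|Q_s\Psi_s|_s\le KR$. Finally, $\|w_th^s\|+\|w_t\dot h^s\|\le C\e^{-\theta(t-s)}$. Using \eqref{lyap} once more, we arrive at $R^2|I|_t\le KR$.
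\end{proof}

\begin{prop}\label{prop:contr}
There is a constant $K$ such that the following holds for $R\ge K$. Let $X$ sweep at the times $t_1<\dots<t_n$, and assume that the intervals $(t_j-2T,t_j)$ are disjoint and contained in $[r,t]$. Then
\[
\nn\tau_{r,t}B\nn_r\le K2^{-n}\nn B\nn_t\qquad\text{for all }B\in\BB.
\]
\end{prop}

\begin{proof}
We first consider a single sweep at time $t$, with $r=t-T$, and claim that
\begin{equation}\label{osc}
\osc_r(\tau_{r,t}B)\le\frac KR\big(\|B\|_t+[B]_t\big).
\end{equation}
Let $f$ be as in Lemma \ref{lem:sweep}. Put $\tilde B:=W(-f)BW(f)$ and $z:=\la\Omega,\tilde B\Omega\ra$. Conjugation by $W(f)$ changes $a$ and $a^*$ only by constants. Hence $[\tilde B]_t\le K[B]_t$. Moreover, $|z|\le K\|B\|_t$.

Let $|\Phi|_r,|\Psi|_r\le1$. We split $\Psi=\Psi'+\Psi''$, where $\Psi'$ is the projection of $\Psi$ to the spectral subspace $\V_r\le R^2$, and we do the same with $\Phi$. Since $\|\Psi''\|\le1/R$, \eqref{lyap} gives $|\U_{t,r}\Psi''|_t\le K/R$. So the terms containing $\Phi''$ or $\Psi''$ contribute at most $K\|B\|_t/R$ to $\la\U_{t,r}\Phi,(B-z)\U_{t,r}\Psi\ra$.

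By \eqref{second}, Lemma \ref{lem:sweep} applies to $\Phi'$ and $\Psi'$. Thus $\tilde\Psi:=W(-f)\U_{t,r}\Psi'$ satisfies $|\tilde\Psi|_t\le K$ and $|A_t\tilde\Psi|_t\le K/R$, and likewise $\tilde\Phi$. The remaining term equals $\la\tilde\Phi,(\tilde B-z)\tilde\Psi\ra$. By Lemma \ref{lem:poinc} it is at most $K[B]_t/R$. This proves \eqref{osc}.

Subtracting a constant from $B$, we may replace the bracket in \eqref{osc} by $\nn B\nn_t$. Next we apply Lemma \ref{lem:two} on $[t-2T,t-T]$ to $B':=\tau_{t-T,t}B$:
\[
\nn\tau_{t-2T,t}B\nn_{t-2T}\le\frac KR[B']_{t-T}+K\osc_{t-T}(B')\le\frac{K_1}R\nn B\nn_t .
\]
So each interval $(t_j-2T,t_j)$ contributes a factor $K_1/R$. By Lemma \ref{lem:two}, each of the $n+1$ complementary intervals contributes at most a factor $K_2$, whatever its length. The assertion follows for $R\ge2K_1K_2$.
\end{proof}

It remains to count the sweeps of $\bar X$. Let $L:=\lceil R^8\rceil$. We denote by $n(r,t)$ the number of points $t_j\in2L\Z$ such that $[t_j-L,t_j+L]\subset[r,t]$ and $\bar X$ sweeps at time $t_j$.

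\begin{lem}\label{lem:prob}
For $R\ge C$ we have $L\ge2T+2$ and
\[
\E\,2^{-n(r,t)}\le2\e^{-\lambda_0(t-r)},\qquad\lambda_0:=\exp(-CR^7)\le\theta.
\]
\end{lem}

The proof is given in Appendix \ref{app}. We now fix $R=K$ so that both Proposition \ref{prop:contr} and Lemma \ref{lem:prob} apply. Then $\lambda_0=\e^{-K}$.

Let $\bar\U$ and $\bar\tau$ be the evolutions associated with $(\bar h,\bar X)$. For $\zeta=(y,z)\in\R^2$ we put
\[
D_\zeta:=\e^{\ii(yq+zp)},\qquad B_t:=\pi_t(D_\zeta),\qquad\bar B_t:=\e^{\ii(y\bar q(t)+z\dot{\bar q}(t))}.
\]
By \eqref{weyl}, $\nn\bar B_t\nn_t\le C(1+|\zeta|)$. Proposition \ref{prop:contr} therefore shows that, for every path of $\bar X$ and every vector $\Psi$,
\begin{equation}\label{forget}
\big|\la\Psi,\bar\tau_{r,t}(\bar B_t)\Psi\ra-\|\Psi\|^2\la\Omega,\bar\tau_{r,t}(\bar B_t)\Omega\ra\big|\le K(1+|\zeta|)\,2^{-n(r,t)}|\Psi|_r^2 .
\end{equation}
Note that $\Psi$ may depend on the entire path. We abbreviate $\mathcal E(\rho):=1+\tr\rho(q^2+p^2)$.

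\begin{prop}\label{prop:char}
There is a function $\chi_\infty$ on $\R^2$ such that, for all $\rho_0$ and $t\ge0$,
\[
\big|\tr\rho(t)D_\zeta-\chi_\infty(\zeta)\big|\le K(1+|\zeta|)^2\e^{-\lambda_0t/2}\mathcal E(\rho_0),\qquad\mathcal E(\rho(t))\le K\mathcal E(\rho_0).
\]
\end{prop}

\begin{proof}
Translations of $s$ leave $\Omega$ invariant, and $\bar X$ is stationary. Hence
\[
\chi_a(\zeta):=\E\la\Omega,\bar\tau_{t-a,t}(\bar B_t)\Omega\ra,\qquad a\ge0,
\]
does not depend on $t$. For $a'\ge a$ we apply \eqref{forget} with $r=t-a$ and $\Psi=\bar\U_{t-a,t-a'}\Omega$. By \eqref{lyap} we have $|\Psi|_r\le K$, so Lemma \ref{lem:prob} gives $|\chi_{a'}-\chi_a|\le K(1+|\zeta|)\e^{-\lambda_0a}$. Thus $\chi_\infty:=\lim_{a\to\infty}\chi_a$ exists, and $\chi_\infty-\chi_a$ obeys the same bound.

By linearity it suffices to treat $\rho_0=|\psi\ra\la\psi|$. Let $\Psi_s:=\U_{s,0}(\psi\otimes\Omega_{\rm b})$. We have $|\Psi_0|_0^2\le\mathcal E(\rho_0)$, and so $|\Psi_s|_s^2\le K\mathcal E(\rho_0)$ for every path. Together with Lemmas \ref{lem:rep} and \ref{lem:el} (i), this proves the bound on $\mathcal E(\rho(t))$.

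Now put $r:=t/2$. Duhamel's formula, \eqref{compare} and Lemma \ref{lem:rep} (iii) yield
\begin{align*}
\E\|\Psi_t-\bar\U_{t,r}\Psi_r\|&\le\int_r^t\E\big\|\big(U(q_0(s))-U(\bar q(s))\big)\Psi_s\big\|\d s\le K\e^{-\theta r}\mathcal E(\rho_0),\\
\E\|(B_t-\bar B_t)\Psi_t\|&\le K(1+|\zeta|)^2\e^{-\theta t}\mathcal E(\rho_0).
\end{align*}
Up to these errors, $\tr\rho(t)D_\zeta=\E\la\Psi_t,B_t\Psi_t\ra$ equals $\E\la\Psi_r,\bar\tau_{r,t}(\bar B_t)\Psi_r\ra$. By \eqref{forget} and Lemma \ref{lem:prob}, the latter differs from $\chi_{t/2}(\zeta)$ by at most $K(1+|\zeta|)\e^{-\lambda_0t/2}\mathcal E(\rho_0)$.
\end{proof}

To identify the limit in equilibrium, suppose that all $\beta_j$ equal $\beta$. Then the spectral density $\Sigma$ in Lemma \ref{lem:rep} (ii) satisfies $\Sigma(-u)=\e^{-\beta u}\Sigma(u)$. So the Gaussian state of $\bar q$ is the $\beta$-KMS state of the coupled harmonic system. For bounded $U$, Araki's perturbation theory provides a $\beta$-KMS state $\omega_U$ of the perturbed dynamics. It is given by a vector in the same GNS space, and this vector depends continuously on the perturbation with respect to bounded strong convergence, see \cite[Section 5.4.1]{BR} and \cite[Theorem 5.1]{DJP03}. The \emph{reduced equilibrium state} is the restriction of $\omega_U$ to the particle. Its characteristic function is $\zeta\mapsto\omega_U(\bar B_0)$.

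We can now state the main result.

\begin{trm}\label{trm:main}
Assume {\bf (B)} and {\bf (C)}. Then there is a density matrix $\rho_\infty$ on $L^2(\R)$ with the following properties:
\begin{enumerate}
\item For every density matrix $\rho_0$ with $\mathcal E(\rho_0)<\infty$,
\[
\|\rho(t)-\rho_\infty\|_1\le CM^\nu\e^{-\lambda t}\mathcal E(\rho_0),\qquad t\ge0,\qquad\lambda=\exp(-CM^\nu).
\]
Here $\nu$ is a numerical constant, and $C$ depends only on $\omega_0$ and the baths.
\item For every density matrix $\rho_0$, $\|\rho(t)-\rho_\infty\|_1\to0$ as $t\to\infty$.
\item If all temperatures are equal and $U$ is bounded, then $\rho_\infty$ is the reduced equilibrium state.
\end{enumerate}
\end{trm}

\begin{proof}
We start with $U\in C_0^\infty$. Take two initial states $\rho_0,\rho_0'$ and times $t\le t'$, and set
\[
\Delta:=\rho(t)-\rho'(t'),\qquad\mathcal E:=\mathcal E(\rho_0)+\mathcal E(\rho_0'),\qquad\epsilon:=\e^{-\lambda_0t/2}.
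\]
Let $\Pi$ be the projection onto the first $N$ Hermite functions. For a density matrix $\rho$ we have $\|\rho-\Pi\rho\Pi\|_1\le2(\tr(1-\Pi)\rho)^{1/2}$. So the moment bound in Proposition \ref{prop:char} gives $\|\Delta-\Pi\Delta\Pi\|_1\le K\mathcal EN^{-1/2}$.

Next let $D=\Pi D\Pi$ with $\|D\|\le1$. The map $D\mapsto(2\pi)^{-1/2}\tr DD_\zeta$ is an isometry from the Hilbert-Schmidt operators to $L^2(\R^2)$. It turns commutators with $q$ and $p$ into multiplications by the components of $\zeta$. The Hilbert-Schmidt norm of $D$ is at most $N^{1/2}$, and each commutator costs a factor $CN^{1/2}$. Hence $\|(1+|\zeta|)^4\tr DD_{-\zeta}\|_{L^2}\le CN^{5/2}$. By Proposition \ref{prop:char} and the Cauchy-Schwarz inequality,
\[
|\tr\Delta D|=\frac1{2\pi}\Big|\int_{\R^2}\tr(\Delta D_\zeta)\tr(DD_{-\zeta})\d\zeta\Big|\le K\mathcal E\epsilon N^{5/2}.
\]
Choosing $N=\lceil\epsilon^{-1/3}\rceil$ we obtain
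\begin{equation}\label{cauchy}
\|\rho(t)-\rho'(t')\|_1\le K\mathcal E\,\e^{-\lambda_0t/12}.
\end{equation}
The constants depend on $U$ only through $M$. By Remark \ref{rem:approx}, \eqref{cauchy} thus holds for every $U$ satisfying {\bf (C)}. It shows that $\rho(t)$ has a limit which is independent of $\rho_0$. Taking $\rho_0'=\rho_0$ and $t'\to\infty$ gives (i). Since $\rho_0\mapsto\rho(t)$ is a contraction in trace norm, (ii) follows by density.

For (iii) let again $U\in C_0^\infty$. The GNS space of $\bar q$ is the subspace of $L^2(\PP;\F)$ generated from the constant vector $\Omega$, where $\PP$ is the law of $Z$. The state $\omega_U$ is given by a unit vector in this space, and its invariance means that $\omega_U(\bar B_0)=\omega_U(\bar\tau_{0,t}(\bar B_t))$. It is therefore enough to show that
\[
\E\la\Psi,\bar\tau_{0,t}(\bar B_t)\Psi\ra\to\chi_\infty(\zeta)\qquad(t\to\infty)
\]
for a dense set of unit vectors $\Psi\in L^2(\PP;\F)$. We take those for which $|\Psi|_0$ is a bounded random variable, and we fix $a>0$. By \eqref{forget}, applied to $\bar\U_{t-a,0}\Psi$, the left hand side equals
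\[
\E\big[\|\Psi\|^2\la\Omega,\bar\tau_{t-a,t}(\bar B_t)\Omega\ra\big]+O(\e^{-\lambda_0a}),\qquad\text{uniformly in }t\ge a.
\]
The second factor is the shift by $t$ of a fixed bounded functional of the increments of $Z$. This shift is mixing, so the expectation tends to $\chi_a(\zeta)$. Now let $a\to\infty$.

For a general bounded $U$, the $U_n$ in Remark \ref{rem:approx} are uniformly bounded. Hence $\omega_{U_n}\to\omega_U$. As (i) is uniform in $n$, the corresponding limit states converge to $\rho_\infty$. This completes the proof.
\end{proof}

\begin{rem}
In the model of \cite{SA} the decay rate is not affected by the perturbation. One cannot expect this for \eqref{qle}, since high barriers should be crossed rarely. We have not tried to optimize $\nu$. The proof uses in an essential way that the temperatures are positive and that $U'$ is bounded. It does not cover potentials of superquadratic growth, and its constants are not uniform in the classical limit.
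\end{rem}

\section{The Higher-Dimensional Case}\label{sec4}

We now let $q,p$ have $d$ components and take $V(x)=\frac12\omega_0^2|x|^2+U(x)$ on $\R^d$. Each component is coupled to its own copy of the baths. Constants may now depend on $d$.

\medskip
\noindent{\bf ($\mathbf{C_d}$) Condition on $\boldsymbol U$:} $U\in C^4(\R^d)$ is real, and its derivatives of orders one to four are bounded by $M\ge1$.
\medskip

The one-particle space is the sum of $d$ copies of $\hh$. We write $h_i^t$ for the copy of $h^t$ in the $i$-th summand, and $\phi_t:=(\phi(h_1^t),\dots,\phi(h_d^t))$. The processes $X$ and $\bar X$ have independent components. Fields from different summands commute. Therefore Section \ref{sec2} and Lemmas \ref{lem:lyap} and \ref{lem:two} carry over, with $h^s\otimes F_s$ replaced by $\sum_ih_i^s\otimes\partial_iU(\phi_s+X_s)$.

What changes is the notion of a sweep. A straight motion averages $U$ in one direction only, so we use a rapidly traversed curve that fills a large region. Let $\mu_0$ be the centred Gaussian measure on $\R^d$ with covariance $R^4$ times the identity. Choose a continuous $1$-periodic curve $Y$ whose occupation measure $\mu$ is within $R^{-2}$ of $\mu_0$ in the Wasserstein distance $W_1$. Such a curve exists: approximate $\mu_0$ by finitely many atoms, let $Y$ rest at each of them for the appropriate time, and move quickly in between. We now say that $X$ sweeps at time $t$ if
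\begin{equation}\label{sweepd}
|X_s-Y(R^2(s-t))|\le1/R\qquad\text{for all }s\in[t-T,t].
\end{equation}

\begin{lem}\label{lem:sweepd}
With the definition \eqref{sweepd}, Lemma \ref{lem:sweep} holds in $d$ dimensions.
\end{lem}

\begin{proof}
As before we may assume $U\in C_0^\infty$. Let $H(x):=\int\nabla U(x+y)\,\mu(\mathrm dy)$. If $\mu$ is replaced by $\mu_0$, then $\nabla H$ changes by at most $CM/R^2$. For $\mu_0$ we can move the derivative onto the Gaussian density. This shows that $\|\nabla H\|_\infty\le CM/R^2$. We take $f:=-\sum_iH_i(0)\int_r^th_i^s\d s$. Arguing as in Lemma \ref{lem:sweep}, we have to prove $|I|_t\le K/R$ for
\[
I:=\sum_i\int_r^tw_th_i^s\otimes\U_{t,s}\big(\partial_iU(\phi_s+X_s)-H_i(0)\big)\Psi_s\d s,
\]
where $|\Psi_s|_s\le K$ and $|\Psi_s|_{2,s}\le KR$. With $Y_s:=Y(R^2(s-t))$ we decompose
\begin{align*}
\nabla U(x+X_s)-H(0)={}&\big(\nabla U(x+X_s)-\nabla U(x+Y_s)\big)+\big(H(x)-H(0)\big)\\
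&+\big(\nabla U(x+Y_s)-H(x)\big).
\end{align*}
The first term and its gradient are bounded by $CM/R$. The second term vanishes at $x=0$, and its gradient is bounded by $CM/R^2$. By the two estimates in Lemma \ref{lem:el} (ii), each of them contributes at most $K/R$ to $|I|_t$.

The third term equals $R^{-2}\partial_sP(x,R^2(s-t))$, where
\[
P(x,\alpha):=\int_0^\alpha\big(\nabla U(x+Y(\alpha'))-H(x)\big)\d\alpha'.
\]
This function is $1$-periodic in $\alpha$. So it is bounded by $CM$, together with its $x$-derivatives up to order three. We integrate by parts as in Lemma \ref{lem:sweep}, with $P_s:=P(\phi_s,R^2(s-t))$ and
\[
Q_s:=\sum_l\Big((\partial_lP)\,\phi(\dot h_l^s)+\frac\ii2\sigma(\dot h_l^s,h_l^s)\,\partial_l^2P\Big),
\]
where the derivatives of $P$ are evaluated at $(\phi_s,R^2(s-t))$. Again $|P_s\Psi_s|_s+|Q_s\Psi_s|_s\le KR$. Hence the third term contributes at most $K/R$ as well.
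\end{proof}

\begin{trm}\label{trm:d}
Assume {\bf (B)} and {\bf ($\mathbf{C_d}$)}. Then there exist a density matrix $\rho_\infty$ on $L^2(\R^d)$ and constants $C_M,\lambda>0$, depending only on $d$, $M$, $\omega_0$ and the baths, such that
\[
\|\rho(t)-\rho_\infty\|_1\le C_M\,\e^{-\lambda t}\big(1+\tr\rho_0(|q|^2+|p|^2)\big),\qquad t\ge0.
\]
The statements (ii) and (iii) of Theorem \ref{trm:main} hold as well.
\end{trm}

\begin{proof}
Proposition \ref{prop:contr} uses the sweeps only through Lemma \ref{lem:sweep}. So it remains valid, and we fix $R$ accordingly. By Remark \ref{rem:probd} below, the bound of Lemma \ref{lem:prob} holds for the sweeps \eqref{sweepd}, with a suitable $L$ and some $\lambda_0>0$. Proposition \ref{prop:char} follows as before.

In the proof of \eqref{cauchy}, let $\Pi$ project onto the Hermite functions of total degree less than $N$. Its rank is at most $N^d$, and we use $d+3$ commutators. This replaces $N^{5/2}$ by $N^{d+3/2}$, and the exponent $\lambda_0/12$ by $\lambda_0/(4d+8)$. The rest of the proof is unchanged.
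\end{proof}

\appendix
\section{Deferred Proofs}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:rep}]
By {\bf (B)} we have $|\kappa(t)|\le C\e^{-\theta_0|t|}$. So the Laplace transform $\tilde\kappa(z)$ is analytic and bounded for $\Re z\ge-\theta_0/2$. On the imaginary axis $\Re\tilde\kappa(\ii u)=\sum_j\gamma_j(u)>0$, and hence $\Re\tilde\kappa>0$ for $\Re z\ge0$.

The Laplace transform of $G$ is $1/\Lambda(z)$, where $\Lambda(z):=z^2+z\tilde\kappa(z)+\omega_0^2$. We have $\Lambda(0)>0$, and $\Re(\Lambda(z)/z)>0$ for $\Re z\ge0$, $z\ne0$. Moreover, $\Lambda(z)=z^2+O(|z|)$. So we can choose $0<\theta<\min\{1/4,\theta_0/4,2\pi/\max_j\beta_j\}$ such that $\Lambda$ has no zero with $\Re z\ge-2\theta$. In this half-plane $1/\Lambda(z)$ and $z/\Lambda(z)-1/(z+1)$ are $O(|z|^{-2})$. Laplace inversion and the equation for $G$ now give
\begin{equation}\label{Gdecay}
|G(t)|+|\dot G(t)|+|\ddot G(t)|\le C\e^{-2\theta t}.
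\end{equation}

With $\bar X$ as in (ii), we define the classical noise
\[
\xi_{\rm c}(t):=\ddot{\bar X}_t+\int_0^\infty\kappa(r)\dot{\bar X}_{t-r}\d r+\omega_0^2\bar X_t .
\]
It is stationary and Gaussian, with the even spectral density $\Sigma_{\rm c}(u)=\varepsilon^2\ell^2\e^{-\ell^2u^2}\Lambda(\ii u)\Lambda(-\ii u)$. Also, $\bar X_t=\int_0^\infty G(r)\xi_{\rm c}(t-r)\d r$.

On the strip $|\Im u|\le\theta$ the functions $\Sigma_j$ are analytic and satisfy $c\,\e^{-|u|^2/c}\le|\Sigma_j(u)|\le C(1+|u|)^{-1}$. We choose first $\ell$ large and then $\varepsilon$ small, so that $|\Sigma_{\rm c}|\le|\Sigma_1|/2$ on this strip. Then
\[
g:=\big(\sqrt{\Sigma_1-\Sigma_{\rm c}},\sqrt{\Sigma_2},\dots,\sqrt{\Sigma_m}\big)
\]
is analytic and bounded there.

We identify $f\in L^2(\R;\C^m)$ with $\hat f(u):=(2\pi)^{-1/2}\int f(s)\e^{\ii us}\d s$. Translation by $t$ then becomes multiplication by $\e^{\ii ut}$. The operator-valued distribution $\xi(t):=\phi(0\oplus\e^{\ii ut}g)+\xi_{\rm c}(t)$ is Gaussian and has the covariance \eqref{noise}. Inserting it into \eqref{harm}, we obtain (i) with
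\[
h^t:=\frac{\dot G(t)+\ii G(t)}{\sqrt2}\oplus\e^{\ii ut}g(u)\int_0^tG(r)\e^{-\ii ur}\d r,\qquad X_t:=\int_0^tG(r)\xi_{\rm c}(t-r)\d r.
\]
We define $\bar h^t$ by dropping the first component and extending the integral to infinity. This gives (ii). Since $G(0)=0$, time derivatives are obtained by replacing $G$ with $\dot G$.

By the Paley-Wiener theorem, $\|w_t^{\pm1}f\|$ is the $L^2$-norm of $\e^{-\ii ut}\hat f(u)$ on the line $\Im u=\mp\theta$. For $|\Im u|\le\theta$ and $t\ge0$, an integration by parts and \eqref{Gdecay} show that
\[
\Big|\int_t^\infty G(r)\e^{-\ii ur}\d r\Big|+\Big|\int_t^\infty\dot G(r)\e^{-\ii ur}\d r\Big|\le\frac{C\e^{-\theta t}}{1+|u|}.
\]
This proves (iii) for the second components, and the $C^1$ property follows by dominated convergence. For the first component and for $X$, (iii) is immediate from \eqref{Gdecay}.
\end{proof}

We use the following consequence of the Cameron-Martin formula \cite{Bo}. If $S$ is a symmetric measurable set of Brownian paths and $\eta\in L^2(\R)$, then the translate of $S$ by $\int\eta$ has probability at least $\e^{-\|\eta\|^2/2}\PP(S)$.

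\begin{proof}[Proof of Lemma \ref{lem:prob}]
Recall that $T=\theta^{-1}\log R$. We take $R$ so large that $2T+2\le R$. There are $N\ge(t-r)/(2L)-2$ windows $I_j:=[t_j-L,t_j+L]\subset[r,t]$. On $[t_j-T,t_j]$ we split
\[
\dot{\bar X}=Y_j+Y_j',\qquad Y_j(s):=\int_{I_j}k'(s-s')\d Z_{s'}.
\]
All suprema below are taken over $[t_j-T,t_j]$. The processes $Y_j$ are independent.

Let $\eta(s'):=R^2(s'-t_j)/\|k\|_{L^1}$ for $|s'-t_j|\le R$, and $\eta(s'):=0$ otherwise. Without the truncation we would have $k'*\eta=R^2$. As $k$ is Gaussian, $\sup|k'*\eta-R^2|\le1$ for large $R$. Also, $\|\eta\|^2\le CR^7$. Furthermore,
\[
\E\sup|Y_j|\le\E|Y_j(t_j)|+\int_{t_j-T}^{t_j}\E|\dot Y_j(s)|\d s\le C(1+T).
\]
Hence $\PP(\sup|Y_j|\le R-2)\ge1/2$ for large $R$. The Cameron-Martin bound now gives
\[
\PP\big(\sup|Y_j-R^2|\le R-1\big)\ge\pi_*:=\tfrac12\e^{-CR^7}.
\]
Let $n_1$ be the number of windows in which this event occurs. By independence, $\E\,4^{-n_1}\le\e^{-3\pi_*N/4}$.

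Next consider the independent, identically distributed variables $\varpi_i:=\max_{0\le s\le1}|Z_{i+s}-Z_i|$, $i\in\Z$. They have Gaussian tails. Integrating by parts on each unit interval outside $I_j$, and using the decay of $k'$ and $k''$, we find
\[
\sup|Y_j'|\le C\e^{-L}\sum_{i\in\Z}\e^{-|i-t_j|}\varpi_i .
\]
The coefficients $c_i:=\sum_j\e^{-|i-t_j|}$ satisfy $c_i\le C$ and $\sum_ic_i\le CN$. Let $n_2$ be the number of windows with $\sup|Y_j'|>1$. Then
\[
\E\,4^{n_2}\le\E\exp\Big(2\sum_j\sup|Y_j'|\Big)\le\prod_i\E\exp\big(C\e^{-L}c_i\varpi_i\big)\le\exp(C\e^{-L}N).
\]
Since $L\ge R^8$, we have $C\e^{-L}\le\pi_*/4$ for large $R$.

A window that is counted by $n_1$ but not by $n_2$ contains a sweep. So $n(r,t)\ge n_1-n_2$, and the Cauchy-Schwarz inequality gives
\[
\E\,2^{-n(r,t)}\le\big(\E\,4^{-n_1}\big)^{1/2}\big(\E\,4^{n_2}\big)^{1/2}\le\e^{-\pi_*N/4}\le2\e^{-\pi_*(t-r)/(8L)}.
\]
Finally, $\pi_*/(8L)\ge\exp(-CR^7)$, and we enlarge $C$ so that this number is at most $\theta$.
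\end{proof}

\begin{rem}\label{rem:probd}
For the sweeps \eqref{sweepd} we split $\bar X=Y_j+Y_j'$ in the same way, with $k$ in place of $k'$. The Fourier transform of $k$ has no zeros. Hence no nonzero measure on $[-T,0]$ annihilates all the functions $k*\eta$, $\eta\in L^2$, and the law of $\bar X$ has full support in $C([-T,0];\R^d)$. So $\bar X$ stays within $1/(3R)$ of the curve in \eqref{sweepd} with some probability $2\pi_*>0$.

For all large $L$ we have $\PP(\sup|Y_j'|>1/(3R))\le\pi_*$. Then $Y_j$ stays within $2/(3R)$ of the curve with probability at least $\pi_*$. We let $n_1$ count these events, and we let $n_2$ count the windows with $\sup|Y_j'|>1/(3R)$. As above, $\E\,4^{n_2}\le\exp(CR\e^{-L}N)$ for large $L$. Choosing $L\ge2T+2$ with $CR\e^{-L}\le\pi_*/4$, we obtain the bound of Lemma \ref{lem:prob} with $\lambda_0=\min\{\theta,\pi_*/(8L)\}$.
\end{rem}

\end{document}
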